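# The number of primes dividing a difference of singular moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of primes dividing the norm of a difference of two distinct singular moduli tends to infinity with the larger discriminant. The bound is effective, and both singular moduli may vary. This settles Campagna's uniformity conjecture for singular S-units and makes the finiteness theorem of Herrero, Menares and Rivera-Letelier effective. When one singular modulus is fixed, the number of primes is at least a power of the discriminant. The quasi-Riemann hypothesis, which these results do not use, gives the exact exponent when moreover the two CM fields differ.

## 1. Introduction

A singular modulus is the $j$-invariant of an elliptic curve with complex multiplication (CM). Its discriminant is that of the endomorphism ring. We write $h(D)$ for the class number and $H_D$ for the Hilbert class polynomial. For a nonzero algebraic integer $\alpha$, let $\omega(\alpha)$ be the number of distinct primes dividing its norm. We call $\alpha$ an $S$-unit if all these primes lie in $S$.

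Let $j_1\ne j_2$ be singular moduli of discriminants $D_1,D_2$, and put
$$\Delta=\max(|D_1|,|D_2|),\qquad X=\sqrt{D_1D_2}.$$

### Previous results

Gross and Zagier [GZ1] factored the norm of $j_1-j_2$ for coprime fundamental discriminants. Their formula bounds the size of the primes that occur. The following is known about how many occur.

- Habegger [Ha] proved that only finitely many singular moduli are units, and Bilu, Habegger and Kühne [BHK] proved that none is. Li [Li] proved that $\omega(j_1-j_2)\ge1$ always.
- Herrero, Menares and Rivera-Letelier [HMR] proved that, for a fixed singular modulus $j_0$ and a fixed finite set $S$, only finitely many $j-j_0$ are $S$-units. Their proof is ineffective.
- Campagna [C1, C2] gave effective results for special sets $S$. These consist of at most two suitable primes or, for $j_0\in\{0,1728\}$, of the ordinary primes of $j_0$ and one further prime. For $j_0=0$, allowing the further prime required GRH.

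The problem of an effective bound for arbitrary $S$ is posed in [C2], together with the following conjecture.

**Uniformity conjecture** (Campagna). For every $s$, only finitely many singular moduli are $S$-units for some set $S$ of $s$ primes.

To my knowledge, the literature contains no lower bound for $\omega(j)$ that tends to infinity. Nor does it contain a finiteness theorem for general $S$ in which both $j_1$ and $j_2$ vary.

### New results

In Theorems A and B, the constants $c,\Delta_0>0$ are absolute and effectively computable.

**Theorem A.** *For any two distinct singular moduli with $\Delta\ge\Delta_0$,*
$$\omega(j_1-j_2)\ge c\log\log\Delta .$$

The discriminants may be equal, and they may have arbitrary conductors. The case $j_1=0$ proves the uniformity conjecture. Let $\Phi_N$ be the classical modular polynomial, so that $\Phi_1(j_1,j_2)=j_1-j_2$.

**Corollary.** *Let $j_1,j_2$ be any singular moduli and let $N\ge1$. If $\Phi_N(j_1,j_2)$ is an $S$-unit, then $N\Delta\le\exp\exp\big(C_0(1+\#S)\big)$, where $C_0$ is absolute and effective.*

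**Theorem B.**

1. *If $D_1\neq D_2$ and $\Delta\ge\Delta_0$, the resultant of $H_{D_1}$ and $H_{D_2}$ has at least $\Delta^{c}$ distinct prime factors.*
2. *Fix a singular modulus $j_0$ of discriminant $D_0$. Then $\omega(j-j_0)\ge|D|^{c/h(D_0)}$ for every singular modulus $j$ of discriminant $D$, once $|D|$ exceeds an effective bound depending on $D_0$.*

Let QRH denote the statement that, for some $\theta<1$, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\theta$. With $\theta=7/8$, this is the main theorem of the recent preprint [OAI]. We keep it as an explicit hypothesis, and use it only in the next theorem.

**Theorem C.** *Assume QRH. If $j_1,j_2$ have different CM fields, $\varepsilon>0$ and $X\ge X_0(\varepsilon)$, then*
$$X^{1-\varepsilon}\gcd(D_1,D_2)^{-1/4}\le\omega(j_1-j_2)\ll X\log X .$$
*In particular, $\omega(j-j_0)=|D|^{1/2+o(1)}$ when $j_0$ is fixed and $j$ has a different CM field.*

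The bound in Theorem A is probably far from the truth. For general pairs with the same CM field, I do not obtain a power of $\Delta$.

### Method

Elkies, Ono and Yang [EOY] count the singular moduli with a given supersingular reduction by counting vectors in Gross's ternary lattice. They estimate this count by the Duke–Iwaniec bound, and deduce that every supersingular invariant is attained.

We use the same correspondence to prove upper bounds, which show that no small set of primes can account for much of the norm of $j_1-j_2$. As in Habegger's strategy [Ha], a height estimate shows that the norm is large. Siegel's ineffective theorem is not needed, because a small class number forces a large height. For Theorem C we run the correspondence in its original direction, lifting two embeddings at once.

## 2. Preliminaries

We take $\overline{\mathbb Q}\subset\mathbb C$ and assume that $|D_1|\le|D_2|=\Delta$, with $\Delta$ large. Implied constants are absolute and effective, except that in §7 they may depend on $\varepsilon$. The divisor function is $\tau$.

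Write $D_i=d_if_i^2$ with $d_i$ fundamental, and let $K_i=\mathbb Q(\sqrt{d_i})$. Square roots of negative numbers have positive imaginary part, so $\sqrt{D_1}\sqrt{D_2}=-X$. For standard facts on class groups and ring class fields, see [Cox].

### Heights and orbits

A singular modulus of discriminant $D$ has Weil height at least $\frac3{\sqrt5}\log|D|-9.79$. If $|D|\ge16$, its height is also at least $3\sqrt{|D|}/h(D)$. Both bounds are in [BHK, §4]. Let $\mathcal H$ be the larger of the heights of $j_1,j_2$. Then
$$\mathcal H\gg\log\Delta,\qquad h(D_i)\gg\sqrt{|D_i|}/\mathcal H. \tag{1}$$
The class number formula for orders now gives
$$h(d_iF^2)\gg\frac{F\sqrt{|d_i|}}{\mathcal H\log^2\Delta}\qquad(1\le F\le\Delta). \tag{2}$$

We consider three types of Galois-stable sets $\Omega$ of pairs of singular moduli with discriminants $(D_1,D_2)$. Each has a size parameter $Y$, a loss parameter $\kappa$, and a polynomial $m(x)$. Put $e=f_1f_2/\gcd(f_1,f_2)^2$.

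| Type | $\Omega$ | $Y$ | $m(x)$ | $\kappa$ |
|---|---|---|---|---|
| (a) | all pairs, with $D_1\ne D_2$ | $X$ | $X^2-x^2$ | $\sqrt{\log\Delta}$ |
| (b) | one orbit, with $K_1\ne K_2$ | $X$ | $X^2-x^2$ | $\log\Delta/\log\log\Delta$ |
| (c) | one orbit, with $K_1=K_2$ | $\sqrt{eX}$ | $2e(X-x)$ | $\log\Delta/\log\log\Delta$ |

In type (c) we have $Y^2=|d_1|\operatorname{lcm}(f_1,f_2)^2$.

**Lemma 1.** (i) *If $K_1\ne K_2$, the image of $\operatorname{Gal}(\overline{\mathbb Q}/K_1K_2)$ in $\mathrm{Cl}(D_1)\times\mathrm{Cl}(D_2)$ contains all squares.*

(ii) *We have $\#\Omega\ge Y\mathcal H^{-2}\exp(-O(\kappa))$. The same holds for a set of the same type whose conductors divide $f_1,f_2$, with its own $Y$ and the original $\mathcal H$ and $\kappa$.*

*Proof.* (i) Ring class fields are generalized dihedral over $\mathbb Q$. Let $\sigma$ fix $K_1$ and have image $a\in\mathrm{Cl}(D_1)$. If $\sigma$ is nontrivial on $K_2$, then $\sigma^2$ maps to $(a^2,1)$. Otherwise, choose $\gamma$ nontrivial on $K_1$ and trivial on $K_2$. Then $\sigma\gamma\sigma^{-1}\gamma^{-1}$ maps to $(a^2,1)$. The second factor is symmetric.

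(ii) Type (a) follows from (2). For type (b), also use (i) and the bound $\#\mathrm{Cl}(D)[2]\ll\tau(|D|)$ from genus theory.

For type (c), the compositum of the two ring class fields has index at most $9$ in the ring class field of conductor $\operatorname{lcm}(f_1,f_2)$. Indeed, the idelic unit groups of the two orders intersect in that of the order of this conductor, and adjoining the roots of unity enlarges each by a factor of at most $3$. Now apply (2). ∎

### Matchings

For a CM curve $E$ of discriminant $D$, let $u_E$ be the endomorphism acting on differentials by $\sqrt D$.

For each prime $p$, fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, with valuation $v$ normalized by $v(p)=1$. Let $W$ be the valuation ring of a sufficiently large finite extension of the completion of $\mathbb Q_p^{\rm ur}$. The CM curves under consideration have good reduction over $W$. Write $\bar E$ for the special fibre.

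A *matching* of $E_1,E_2$ at $p$ is an isomorphism $\bar E_1\cong\bar E_2$. A matching at $\infty$ is an orientation-preserving isomorphism $H_1(E_1,\mathbb Z)\cong H_1(E_2,\mathbb Z)$. A matching places $u_1=u_{E_1}$ and $u_2=u_{E_2}$ in one ring $R$, namely $\operatorname{End}\bar E_1$ or $M_2(\mathbb Z)$. Its *invariant* $x$ is defined by
$$u_1u_2+u_2u_1=-2x. \tag{3}$$
Since $(D_i+u_i)/2\in R$, the invariant is an integer congruent to $D_1D_2$ modulo $2$.

At $\infty$, a common oriented basis gives period points $z_1,z_2$ in the upper half-plane. They are roots of primitive positive forms $Q_i=(a_i,b_i,c_i)$, and
$$x=2a_1c_2+2a_2c_1-b_1b_2=X\cosh\operatorname{dist}(z_1,z_2). \tag{4}$$

At $p$, positivity of the degree gives $|x|\le X$. Letting (3) act on the Lie algebra gives
$$v\big(2(X-x)\big)>0. \tag{5}$$
In all three types, $2(X-x)$ divides $m(x)$ in the ring of algebraic integers, because $(X+x)/2$ is integral.

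We also use the following saturation property: if $p\nmid N$ and $N\phi:\bar E_1\to\bar E_2$ lifts to characteristic zero, then $\phi$ lifts. This holds because reduction is bijective on $N$-torsion.

**Lemma 2.** *Fix $D_1,D_2$. Consider matchings at $\infty$, or supersingular matchings at a prime $p\nmid f_1f_2$. Each isomorphism class of triples $(R,u_1,u_2)$ arises from $O(1)$ pairs $(j_1,j_2)$.*

*Proof.* At $\infty$, the curve $E_i$ is $\mathbb R^2/\mathbb Z^2$ with complex structure $u_i/\sqrt{|D_i|}$.

At $p$, Deuring's correspondence [Vo, Ch. 42] gives $O(1)$ isomorphism classes of supersingular curves $E_0$ equipped with an isomorphism $R\cong\operatorname{End}E_0$. It remains to show that $(\bar E,u_E)$ determines $E$ when its conductor $f$ is prime to $p$.

Let $E^*$ have the same discriminant as $E$, and let $\iota:\bar E\to\bar E^*$ be an isomorphism respecting $u$. Choose an isogeny $\lambda:E\to E^*$ of degree $N$ prime to $p$. Then $\hat\lambda\iota$ commutes with $u_E$, so it is an integer of the CM field. Hence $fN\iota=\lambda\circ(f\hat\lambda\iota)$ lifts, and by saturation so does $\iota$. ∎

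## 3. Deep congruences force divisibility

Fix a prime $p$.

**Lemma 3.** *If $v(j_1-j_2)>0$, then $E_1$ and $E_2$ are isomorphic modulo an element $\varpi\in W$ with $v(\varpi)=v(j_1-j_2)/12$.*

*Proof.* For odd $p$, use the model $y^2=z(z-1)(z-a)$, where $a$ is a root of
$$F_j(a)=(a^2-a+1)^3-\tfrac{j}{256}\,a^2(a-1)^2 .$$
For $p=2$, use $y^2+azy+y=z^3$, where $a$ is a root of
$$F_j(a)=a^3(a^3-24)^3-j(a^3-27).$$
In both cases $F_j$ is monic and integral of degree at most $12$, and each root gives a model with good reduction.

Fix a root $a_1$ of $F_{j_1}$. Then $v(F_{j_2}(a_1))\ge v(j_1-j_2)$. So some root $a_2$ of $F_{j_2}$ satisfies $v(a_1-a_2)\ge v(j_1-j_2)/12$. ∎

We next remove $p$ from the conductors. Let $E=\mathbb C/L$ have conductor $f$, and put $s=v(f)$. Let $\mathcal O'$ be the order of conductor $f/p^s$, and set $E'=\mathbb C/\mathcal O'L$. The isogeny $\pi:E\to E'$ is cyclic of degree $p^s$. Its kernel is the subgroup killed by the ideal $p^s\mathcal O'$ of $\operatorname{End}E$, so $E\mapsto E'$ commutes with Galois conjugation. Primed symbols will refer to the pair $(E_1',E_2')$.

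**Proposition 4.** *Let $j_1\neq j_2$, and let $\iota$ be an isomorphism $E_1\cong E_2$ modulo $\varpi$, where $\nu=v(\varpi)>1/(p-1)$. Let $x$ be the invariant of the resulting matching. Then:*

1. *$x\ne X$, and the reduction is supersingular.*
2. *$v(f_1)=v(f_2)=:s$, and $\iota$ induces a matching of $E_1',E_2'$ with invariant $x'=x/p^{2s}$.*
3. *The number $\xi=2(X'-x')$ satisfies $0<v(\xi)<\infty$ and $\nu\le2+v(\xi)$.*

*Proof.* The ideal $\varpi W$ has topologically nilpotent divided powers, so Grothendieck–Messing theory [Me, Ch. V] applies. A homomorphism modulo $\varpi$ induces a map on $H^1_{\rm dR}(\,\cdot\,/W)$, compatibly with sums and composition. This map respects the Hodge lines modulo $\varpi$. The homomorphism lifts to $W$ if and only if the map respects them exactly, and the map is then the usual pullback.

Use $\iota$ to identify the two cohomology groups with one module $M$, containing Hodge lines $F_1\equiv F_2\pmod\varpi$. The line $F_i$ is the $\sqrt{D_i}$-eigenline of $u_i^*$. Endomorphisms modulo $\varpi$ inject into $\operatorname{End}\bar E_1$, so relations between $u_1$ and $u_2$ on the special fibre also hold on $M$.

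(1) Suppose $x=X$. Then $K_1=K_2$, and
$$(f_2u_1-f_1u_2)^2=2f_1f_2(x-X)=0 .$$
Thus $f_2u_1=f_1u_2$, and so $F_1=F_2$. Then $\iota$ lifts, contradicting $j_1\ne j_2$.

If the reduction were ordinary, $u_i$ would act on the height-one formal group as $\sqrt{D_i}\in\mathbb Z_p$. Then (3) would give $x=X$.

(2) Let $a(E)$ be the minimum of $1$ and the valuation of the coefficient of $T^p$ in the formal multiplication $[p](T)$. By the theory of quasi-canonical liftings [G1, Prop. 5.3], $a(E)\ge1/2$ when $s=v(f)=0$. When $s\ge1$,
$$a(E)=\frac1{p^s+p^{s-1}}\quad(p\text{ inert}),\qquad a(E)=\frac1{2p^s}\quad(p\text{ ramified}).$$
If $v(f_1)<v(f_2)$, it follows that $a(E_2)<\min(a(E_1),\nu)$. This is impossible for curves isomorphic modulo $\varpi$. By symmetry, $v(f_1)=v(f_2)$.

A supersingular curve has a unique subgroup scheme of order $p^s$. Hence $\iota$ descends to $\bar E_1'\cong\bar E_2'$. The isogeny $\pi$ carries $u_i/p^s$ to $u_i'$, so $x'=x/p^{2s}$.

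(3) The bounds $0<v(\xi)<\infty$ follow from (5) and part (1). For the last bound, we first show that $p^{1-s}u_E^*$ preserves $M$ for $E=E_1,E_2$.

The formal group of $E'$ has multiplication by the discrete valuation ring $\mathcal O'\otimes\mathbb Z_p$. Let $\Pi$ be a uniformizer of this ring and $q$ the size of its residue field. By Weierstrass preparation, the valuation of the derivative of an isogeny of formal groups is the sum of the valuations of its nonzero kernel points. So the $q^k-q^{k-1}$ points with annihilator $(\Pi^k)$ have total valuation $v(\Pi)$. The units permute these points transitively, so their valuations are equal.

In both the inert and the ramified case, a point of order $p^n$ therefore has valuation at most $1/(2p^{2n-2}(p-1))$. The dual isogeny $\hat\pi:E'\to E$ has cyclic kernel. Its derivative thus has valuation at most
$$\sum_{n\ge1}\frac{p^{n-1}(p-1)}{2p^{2n-2}(p-1)}\le1 .$$
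This derivative is the map induced by $\pi^*$ on the quotients of $H^1_{\rm dR}$ by the Hodge lines. If $F$ is the Hodge line of $E$, we get
$$pM\subset F+\pi^*H^1_{\rm dR}(E'/W)\subset M .$$
The middle module is stable under $p^{-s}u_E^*$, which proves the claim.

Put $w_i=p^{1-s}u_i^*\in\operatorname{End}M$, so that $w_1w_2+w_2w_1=-2p^2x'$. Modulo $\varpi M$, each $w_i$ multiplies a generator of $F_1$ by $p\sqrt{D_i'}$. Hence $-2p^2X'\equiv-2p^2x'\pmod\varpi$, that is, $\nu\le2+v(\xi)$. ∎

## 4. Counting matchings

The next lemma is a uniform form of the Venkov–Pall bound behind Linnik's basic lemma; compare [ELMV].

**Lemma 5.** *Let $a,b,y$ be integers with $m=ab-y^2\ne0$. Let $g$ be the largest integer with $g^2\mid\gcd(a,b,y)$. Consider triples $(R,w_1,w_2)$, where $R$ is a maximal order in a quaternion algebra over $\mathbb Q$, possibly split, and $w_1,w_2\in R$ have trace zero and satisfy*
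$$w_1^2=a,\qquad w_2^2=b,\qquad w_1w_2+w_2w_1=-2y .$$
*There are $O(g\,\tau(|m|))$ isomorphism classes of such triples.*

*Proof.* Since $m\neq0$, the relations define a quaternion algebra. We must count its maximal orders containing $w_1,w_2$, and this can be done one prime $\ell$ at a time. A ramified prime contributes one order. At a split prime we count the vertices of the subtree $V$ of the Bruhat–Tits tree formed by the lattices stable under both $w_i$.

If $V$ contains a path of length $n$, the $w_i$ are simultaneously triangular modulo $\ell^n$. The relations then give $\ell^n\mid4m$. So a longest path in $V$ has at most $v_\ell(4m)+1$ vertices.

Suppose a vertex of $V$ has distance $r\ge1$ from such a path. By maximality, its nearest vertex on the path has three branches of length $r$ in $V$. The $w_i$ therefore preserve three lines modulo $\ell^r$ that are distinct modulo $\ell$, so they are scalar modulo $\ell^r$. Having trace zero, they satisfy $2w_i\equiv0\pmod{\ell^r}$. This gives $\ell^{2r}\mid8\gcd(a,b,y)$, and hence $\ell^r\mid4g$.

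It follows that $\#V\le(v_\ell(4m)+1)\,\ell^{v_\ell(4g)}$. Multiply over $\ell$. ∎

We need one elementary fact, which follows by factoring over $\overline{\mathbb Q}_\ell$.

**(Q)** Let $P$ be a power of a prime $\ell$. The integers at which an integral quadratic polynomial with leading coefficient $\alpha\neq0$ is divisible by $P$ lie in at most two residue classes modulo a power of $\ell$ that is at least $(P/\ell^{v_\ell(\alpha)})^{1/2}$.

**Proposition 6.** *Let $\Omega$ have type (a), (b) or (c), with both discriminants at most $\Delta$ in absolute value. Pairs with equal entries are allowed. Each of the following conditions holds for at most $Yr^{1/24}\exp(O(\kappa))$ pairs in $\Omega$.*

1. *There is a matching at $\infty$ with $X<x\le(1+r)X$. Here $0<r\le1$ is given.*
2. *There is a supersingular matching at $p$ with $m(x)\ne0$ and $P\mid m(x)$. Here $P$ is a given power of a prime $p\nmid f_1f_2$, and $r=1/P$.*

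*Proof.* We assign to each matching a parameter in a finite set $T$. Each parameter carries integers $g$ and $m\neq0$, and accounts for $O(g\,\tau(|m|))$ pairs. Let $T_0\subset T$ be the set of parameters satisfying the condition in question. We shall prove
$$\sum_T g^{3/2}+\sum_T\tau(|m|)^6\le Y\exp(O(\kappa)),\qquad \#T_0\ll Yr^{1/4}. \tag{6}$$
Hölder's inequality with exponents $3/2,6,6$ then gives the result.

**Types (a) and (b).** Take $T=\{x\in\mathbb Z:|x|\le2X,\ m(x)\ne0\}$. Apply Lemmas 2 and 5 with $w_i=u_i$, so that $g^2\mid\gcd(D_1,D_2,x)$. Since $g^2\le X$,
$$\sum_Tg^{3/2}\ll X\sum_{g\mid D_1}g^{-1/2}\le X\exp\big(O(\sqrt{\log\Delta})\big).$$

For the second sum we use a device of van der Corput. Write $|m|=p_1\cdots p_k$ with $p_1\le\dots\le p_k$, and put $a=p_{k-1}p_{k-3}\cdots$. Then $a\le\sqrt{|m|}\le2X$. The primes dividing $a$ contribute at most $\tau(a)^2$ to $\tau(|m|)$. Every other prime occurs once in the list, and either comes first or directly follows a prime dividing $a$. Therefore $\tau(|m|)\le2\tau(a)^3$. By (Q),
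$$\sum_T\tau(|m|)^6\ll X\prod_{\ell\le2X}\Big(1+2\sum_{k\ge1}(k+1)^{18}\ell^{-\lceil k/2\rceil}\Big)\ll X(\log X)^{O(1)} .$$

Under either condition, $\#T_0\ll X\sqrt r+1$, using (Q) for condition 2. If $T_0$ is nonempty, then $m\neq0$ forces $r\gg X^{-2}$. So $\#T_0\ll X\sqrt r$, and (6) holds.

**Type (c).** Here $\Omega$ can be much smaller than the range of $x$, so we need a finer parameter. The parametrization is in the spirit of [GZ2] and [Kh].

*The parameter.* Let $\Lambda=\operatorname{Hom}(E_1,E_2)$ and $f_0=\gcd(f_1,f_2)$. Locally the period lattices are principal over their orders, and $\Lambda$ becomes $f_2/f_0$ times the order of conductor $f_0$. Hence the degree form on $\Lambda$ is $e$ times a primitive form of discriminant $d_1f_0^2$.

Choose a basis $\lambda_1,\lambda_2$ in which the degree form $(A,B,C)$ is reduced. Then
$$|B|\le A\le C,\qquad 4AC-B^2=Y^2\asymp AC .$$
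Transport this basis to every pair in $\Omega$ by a Galois automorphism.

A matching embeds $\Lambda$ in $R$, carrying degree to reduced norm. Its parameter is $t=(t_1,t_2)$, where $t_i=\operatorname{tr}\lambda_i$. Put
$$Q^*(t)=Ct_1^2-Bt_1t_2+At_2^2 .$$
The map $\lambda\mapsto(u_2/f_2)\lambda(u_1/f_1)^{-1}$ is an isometric involution of $R\otimes\mathbb Q$ with fixed space $\Lambda\otimes\mathbb Q$. So the orthogonal projection of $1$ onto this space is $\frac12\big(1+(u_2/f_2)(u_1/f_1)^{-1}\big)$. Computing its norm from the Gram matrix of $\Lambda$, and again from (3), gives
$$\frac{Q^*(t)}{Y^2}=\frac{X+x}{2X}. \tag{7}$$

Apply Lemma 5 to $w_i=2\lambda_i-t_i$. Its data are
$$a=t_1^2-4A,\qquad b=t_2^2-4C,\qquad y=2B-t_1t_2 .$$
By (7),
$$ab-y^2=4\big(Y^2-Q^*(t)\big)=2e(X-x)=m(x).$$
The elements $\hat\lambda_1\lambda_2-\hat\lambda_2\lambda_1$ and $\lambda_1\hat\lambda_2-\lambda_2\hat\lambda_1$ are nonzero rational multiples of $u_1$ and $u_2$. So $t$ and $(R,w_1,w_2)$ determine $u_1,u_2$ up to sign. By Lemmas 2 and 5, each $t$ accounts for $O(g\,\tau(|m|))$ pairs.

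Take $T=\{t\in\mathbb Z^2:Q^*(t)\le\frac32Y^2,\ m\ne0\}$. It lies in a box $|t_1|\ll\sqrt A$, $|t_2|\ll\sqrt C$, which has $O(Y)$ points.

*The two sums.* The divisor bound gives $\tau(|m|)\le\exp(O(\kappa))$, which handles the second sum in (6).

For the first, suppose that $k^2$ divides $a$, $b$ and $y$. Then $16AC\equiv t_1^2t_2^2\equiv4B^2\pmod{k^2}$, so $k^2\mid4Y^2$. We count the possible $t$ for a given $k$.

- If $ab\ne0$, then $k\ll\sqrt A$. By (Q), each $t_i$ lies in at most $\tau(k)$ classes modulo $k$. This leaves $O(\tau(k)^2Y/k^2)$ parameters.
- If $ab=0$, one coordinate of $t$ is nonzero and fixed up to sign, and $y$ then determines the other. Since $m=-y^2\ne0$, the integer $y$ is a nonzero multiple of $k^2$ of size $O(Y)$. This leaves $O(Y/k^2)$ parameters.

Hence $\sum_Tg^{3/2}\ll Y\tau(4Y^2)^3\le Y\exp(O(\kappa))$.

*Condition 1.* By (7), $0<Q^*(t)-Y^2\le rY^2$. For each $t_1$, this allows $O(\sqrt{rC}+1)$ values of $t_2$. If $T_0$ is nonempty, then $r\ge Y^{-2}\gg C^{-2}$, so $1\ll\sqrt C\,r^{1/4}$. Thus $\#T_0\ll Yr^{1/4}$.

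*Condition 2.* We may assume that $P\le4Y^2\ll C^2$. If $A\le\sqrt P$, then for each $t_1$ fact (Q) allows $O(\sqrt CP^{-1/4}+1)=O(\sqrt CP^{-1/4})$ values of $t_2$.

Suppose instead that $A>\sqrt P$. Since $p\nmid e$, the form $Q^*$ is prime to $p$ on one of $(1,0)$, $(0,1)$, $(1,1)$. Cover the box by $O(\sqrt C)$ segments in that direction, each with $O(\sqrt A)$ lattice points. By (Q), each segment contains $O(\sqrt AP^{-1/2}+1)=O(\sqrt AP^{-1/4})$ solutions.

In both cases $\#T_0\ll YP^{-1/4}$. This proves (6). ∎

## 5. Proof of Theorem A

Let $\Omega$ be of any of the three types, consisting of pairs with $j_1\ne j_2$. Write $\mathbb E$ for the average over $\Omega$. Put
$$Z=\mathcal H^2\exp(C_1\kappa),$$
with $C_1$ a large absolute constant. By Lemma 1, each condition in Proposition 6 holds for a proportion at most $Zr^{1/24}$ of the pairs. By (1), $\log Z=o(\mathcal H)$, effectively. We shall use
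$$\int_0^\infty\min\big(\mu,Z\exp(-z/24)\big)\,dz\ll\mu\log(3Z/\mu)\qquad(0<\mu\le1). \tag{8}$$

Define the contribution of $p$ by
$$\beta_p=\mathbb E\,[v(j_1-j_2)]\,\log p .$$
The product of $j_1-j_2$ over $\Omega$ is a nonzero rational integer. So $\mathbb E\log|j_1-j_2|=\sum_p\beta_p$, and $\beta_p>0$ exactly for the primes dividing that integer.

### The total contribution is large

Let $\delta>0$ be the hyperbolic distance between the points $j_1,j_2$ of the modular curve. Then
$$|j_1-j_2|\gg\max(1,|j_1|,|j_2|)\,\min(1,\delta)^3. \tag{9}$$
When both values are bounded, this holds because the ramification indices of the $j$-function are at most $3$. When one value is large and at least twice the other in absolute value, it is trivial. In the remaining case both are large. Take $z_1,z_2$ in the standard fundamental domain. Since $1/j$ is a local coordinate at the cusp,
$$|j_1-j_2|/|j_1|\asymp|1-\exp(2\pi i(z_1-z_2))|\gg\min(1,\delta).$$

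By (4), a pair with $\delta\le r\le1$ satisfies condition 1 of Proposition 6. So (8), with $\mu=1$, gives $\mathbb E\log^+(1/\delta)\ll\log Z$. Averaging the logarithm of (9), we obtain, for large $\Delta$,
$$\sum_p\beta_p\ge\mathcal H-O(\log Z)\ge\mathcal H/2. \tag{10}$$

### Each contribution is small

Fix $p$ and put $\nu=v(j_1-j_2)/12$. Call a pair *close* if $\nu>1/(p-1)$, and let $\mu_p$ be the proportion of close pairs. The other pairs contribute $O((\log p)/p)$ to $\beta_p$.

Suppose that close pairs exist. For each of them, Lemma 3 and Proposition 4 give a supersingular matching of $(E_1',E_2')$ with invariant $x'\neq X'$. Let $m'$ be the corresponding value of $m$. Call the pair *exceptional* if $m'=0$. This can happen only in type (a), with $K_1=K_2$ and $x'=-X'$.

For a close pair that is not exceptional, $\xi$ divides the nonzero integer $m'$. Proposition 4 gives
$$v(m')\ge1,\qquad \nu\le2+v(m')\le3v(m').$$

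The map $(j_1,j_2)\mapsto(j_1',j_2')$ sends $\Omega$ onto a set $\Omega'$ of the same type. By Galois equivariance, its fibres have equal size. Apply Proposition 6 and Lemma 1 to $\Omega'$. For each $n\ge1$, the proportion of pairs in $\Omega$ that are close, are not exceptional, and have $p^n\mid m'$ is at most
$$\min(\mu_p,\,Zp^{-n/24}). \tag{11}$$
Sum over $n$ and compare the sum with the integral (8). For any positive $\mu$ with $\mu_p\le\mu\le1$, we obtain
$$\beta_p\ll\frac{\log p}{p}+\mu\log\frac{3Z}{\mu}+\beta_p^{\rm exc}, \tag{12}$$
where $\beta_p^{\rm exc}$ is the contribution of the exceptional pairs.

Now let $\Omega$ be the Galois orbit of the pair in Theorem A. There are no exceptional pairs, so (12) with $\mu=1$ gives $\beta_p\ll\log Z$ for every $p$. By (10) and (1),
$$\omega(j_1-j_2)\gg\frac{\mathcal H}{\log\mathcal H+\log\Delta/\log\log\Delta}\gg\log\log\Delta .$$
This proves Theorem A. ∎

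*Proof of the Corollary.* By symmetry and Galois conjugation, assume that $|D_2|=\Delta$ and $E_2=\mathbb C/\mathcal O$, where $\mathcal O$ is the order of discriminant $D_2$. The curve $\mathbb C/(\mathbb Z+N\mathcal O)$ is cyclically $N$-isogenous to $E_2$, and its invariant $j^*$ has discriminant $N^2D_2$. The algebraic integer $j_1-j^*$ divides $\Phi_N(j_1,j_2)$, so it is an $S$-unit. Apply Theorem A. ∎

## 6. Proof of Theorem B

Here we use the theta series of [EOY]. Let $p$ be odd, let $R$ be the endomorphism ring of a supersingular curve in characteristic $p$, and let
$$L=\{u\in\mathbb Z+2R:\operatorname{tr}u=0\}$$
be its Gross lattice. This ternary lattice has level $4p$. Its primitive vectors of norm $|D|$ correspond to optimal embeddings in $R$ of the order of discriminant $D$ [G2, §12]. Let $r_L^*(|D|)$ be their number.

**Lemma 7.** *There is an absolute constant $A_0\ge1$ such that, if $p$ does not divide the conductor of $D$,*
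$$r_L^*(|D|)\ll h(D)/p+p^{A_0}|D|^{1/2-1/30}.$$

*Proof.* We use Blomer's uniform version [Bl] of the Duke–Iwaniec bound. For a positive ternary form of level $N$, the number of representations of $n$ differs from its spinor genus average by $O_\varepsilon(N^{A_0}n^{1/2-1/28+\varepsilon})$. This cusp form estimate is effective.

When $N/4$ is squarefree, the spinor genus and genus averages agree [SP]. By Gross's formula for the Eisenstein series ([G2, §12], [EOY, §3]), the genus average of the primitive representation numbers is at most $24h(D)/(p-1)$. Möbius inversion over the conductor gives the lemma. ∎

Let $\Omega$ have type (a), and let $\beta_p,\mu_p,Z$ refer to this set. Thus
$$\log Z\ll\log\mathcal H+\sqrt{\log\Delta}.$$
For part 1 of the theorem, let $S$ be the set of primes dividing the resultant, and put $I=1$. For part 2, take $D_1=D_0$ and $D_2=D$, let $S$ be the set of primes dividing the norm of $j-j_0$, and put $I=h(D_0)$. In both cases
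$$\mathcal H\le2I\sum_{p\in S}\beta_p. \tag{13}$$
For part 1 this is (10). For part 2, apply (10) to the orbit of $(j_0,j)$. That orbit has density at least $1/I$ in $\Omega$, and all valuations are nonnegative.

For an exceptional pair, $\xi=4|d_1|f_1'f_2'$, so $0<v(\xi)\le5$. Hence $p\le4\Delta$ and $\nu\le7$, which gives
$$\beta_p^{\rm exc}\ll\mu_p\min(\log p,\log\Delta). \tag{14}$$

Put $\vartheta=1/(60A_0)$ and $\eta=\vartheta/100$. If $\mathcal H>\Delta^\eta$, then (12) and (14) give $\beta_p\ll\log\mathcal H$. By (13), $\#S\gg\mathcal H/(I\log\mathcal H)$, which suffices. So we may assume that $\mathcal H\le\Delta^\eta$. Then
$$h(D_2)\gg\Delta^{1/2-\eta},\qquad Z\ll\Delta^{3\eta}.$$
We claim that
$$\mu_p\ll1/p+\Delta^{-\eta}\quad\text{for all }p. \tag{15}$$

Fix $E_1$. Each $j_2$ close to $j_1$ yields, by Lemma 3, an element $u_2\in R=\operatorname{End}\bar E_1$. Distinct $j_2$ yield distinct elements. Otherwise two nonisomorphic curves of discriminant $D_2$ would be isomorphic modulo an element of valuation greater than $1/(p-1)$, with invariant $|D_2|$. This would contradict Proposition 4(1).

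The order $\mathbb Q(u_2)\cap R$ has discriminant $D_2'$. Indeed, it agrees with $\operatorname{End}E_2$ away from $p$ by saturation. It is maximal at $p$ because $R\otimes\mathbb Z_p$ contains every integral element of its algebra. So $u_2/p^s$ is a primitive vector of norm $|D_2'|$ in the Gross lattice.

For odd $p\le\Delta^\vartheta$, Lemma 7 therefore gives
$$\mu_p\ll\frac{h(D_2')}{p\,h(D_2)}+\Delta^{1/60-1/30+\eta}\ll\frac1p+\Delta^{-\eta}.$$
For $p=2$, (15) is trivial.

Now let $p>\Delta^\vartheta$. An exceptional pair has $f_1u_2=-f_2u_1$, so there is at most one for each $j_1$. Together with (11) for $n=1$, this gives
$$\mu_p\le Zp^{-1/24}+1/h(D_2)\ll\Delta^{-\eta}.$$
This proves (15).

Combining (12), (14) and (15), we find
$$\beta_p\ll\frac{\log p+\log Z}{p}+\Delta^{-\eta}\log\Delta .$$
If $\#S>\Delta^{\eta/2}$, we are done. Otherwise Mertens' estimates and (1) give
$$\sum_{p\in S}\beta_p\ll\log(2\#S)+\log Z\,\log\log\Delta=\log(2\#S)+o(\mathcal H).$$
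By (13), $\log\#S\gg\mathcal H/I\gg(\log\Delta)/I$, once $\Delta$ exceeds an effective bound depending on $I$. ∎

## 7. Proof of Theorem C

Now $K_1\neq K_2$, so $X$ is irrational. By (5), every prime dividing the norm of $j_1-j_2$ divides one of the nonzero integers $X^2-x^2$ with $|x|\le X$. This gives the upper bound.

For the lower bound, we find many $x$ that are invariants of matchings at large primes. Put $n(x)=(X^2-x^2)/4$ and $\chi_i=\left(\frac{D_i}{\cdot}\right)$.

Let $x\equiv D_1D_2\pmod2$. The relations $u_i^2=D_i$ and (3) define the quaternion algebra $B_x=(D_1,-n(x))_{\mathbb Q}$. With $\phi_i=(D_i+u_i)/2$, the elements $1,\phi_1,\phi_2,\phi_1\phi_2$ span an order $R_x$ of reduced discriminant $|n(x)|$.

### Step 1: selecting the Galois orbit

Let $Q_i$ be the primitive positive form attached to $j_i$. Intrinsically, it is the form $z\mapsto\frac12\langle z,u_iz\rangle$ on $H_1(E_i,\mathbb Z)$. Let $G$ be the product of the odd primes dividing both discriminants, so $G\le X$. For a prime $\ell\mid G$, put
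$$\epsilon_\ell=\left(\frac{2\alpha_1\alpha_2}{\ell}\right),$$
where $\alpha_i$ is any value of $Q_i$ prime to $\ell$.

Choose $x_0\equiv D_1D_2\pmod 2$ as follows.

- If both $D_i$ are even, each $Q_i$ is the square of a linear form modulo $2$. Choose a matching at $\infty$ that makes these linear forms independent, and let $x_0$ be its invariant. By (4), $x_0\equiv2\pmod4$, so $n(x_0)$ is odd.
- If $D_1D_2\equiv1\pmod8$, choose $x_0^2\equiv D_1D_2-16\pmod{32}$.
- In the remaining cases, choose any $x_0$ with $n(x_0)$ odd.

Define
$$\mathcal A=\Big\{x\in\mathbb Z:\ 0<x<X,\ \ x\equiv x_0\ (\mathrm{mod}\ 32),\ \ \left(\tfrac x\ell\right)=\epsilon_\ell\text{ for all }\ell\mid G\Big\}.$$
For $x\in\mathcal A$ we have $v_2(n(x))\in\{0,2\}$, and $n(x)$ is odd if $D_1D_2$ is even.

**Lemma 8.** *Let $(j_1^*,j_2^*)$ have discriminants $(D_1,D_2)$. If it has a matching at a prime $p\nmid2D_1D_2$ with invariant $x\in\mathcal A$, then it is Galois conjugate to $(j_1,j_2)$.*

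*Proof.* Let $Q_i^*$ be the form attached to $j_i^*$. For $\ell\neq p$, the matching identifies the two Tate modules and respects the Weil pairing. So the first formula in (4) holds for $Q_1^*,Q_2^*$ over $\mathbb Z_\ell$.

We claim that for each $\ell\mid2D_1D_2$ there is a unit $c_\ell$ with $Q_i^*\cong c_\ell Q_i$ over $\mathbb Z_\ell$ for both $i$. Recall that a form representing a unit $\alpha$ is isometric to $\alpha$ times the principal form of its discriminant. Also, a form of unit discriminant represents every unit. So the claim is clear unless $\ell$ divides both discriminants.

Suppose $\ell\mid G$. Write $Q_i^*\equiv\alpha_i^*L_i^2\pmod\ell$ with $L_i$ linear. Then $x\equiv2\alpha_1^*\alpha_2^*\det(L_1,L_2)^2\pmod\ell$. Since $x\in\mathcal A$, the products $\alpha_1^*\alpha_2^*$ and $\alpha_1\alpha_2$ have the same Legendre symbol. This gives the claim.

Suppose $\ell=2$ divides both discriminants. Then $R_x$ and $R_{x_0}$ are maximal at $2$, and their multiplication tables agree modulo $8$. Every automorphism of $M_2(\mathbb Z/8)$ is inner, so the two pairs $(\phi_1,\phi_2)$ are conjugate modulo $8$. Up to a change of variables, conjugation multiplies both forms by the same unit. Units congruent modulo $8$ differ by a square, so the claim follows.

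Choose a prime $l$ that is sufficiently close to $c_\ell$ in $\mathbb Z_\ell$ for every $\ell\mid2D_1D_2$. The values of $Q_i$ and $Q_i^*$ prime to $D_i$ lie in the kernel of $\chi_i$. Hence $l$ splits in both fields. A Frobenius element at $l$ composes each $Q_i$ with a form representing $l$, and so moves it into the genus of $Q_i^*$. Genera are cosets of the squares, so Lemma 1(i) completes the proof. ∎

### Step 2: sieving

Let $\mathcal P$ consist of the odd primes $\ell\nmid G$ such that $\ell\mid D_1D_2$ or $\chi_1(\ell)=\chi_2(\ell)=-1$. The congruence $n(x)\equiv0\pmod\ell$ has $\rho(\ell)=1$ root in the first case and $\rho(\ell)=2$ roots in the second. Extend $\rho$ multiplicatively. Fix $0<\varepsilon<1/40$ and put
$$z=X^{1-3\varepsilon}G^{-1/4}>X^{2/3},\qquad M=\frac{X\varphi(G)}{32\,G\,\tau(G)}=X^{1-o(1)}.$$

Burgess's theorem [Bu] bounds a nonprincipal character sum to the squarefree modulus $G$, over any interval of length $N$, by $N^{1-1/r}G^{(r+1)/(4r^2)+o(1)}$ up to a constant, for each fixed integer $r\ge1$. Expand the conditions at $G$ into characters, split into progressions modulo $32k$, and take $r>1/\varepsilon$. For squarefree $k\le zX^{2\varepsilon}$ composed of primes in $\mathcal P$, this gives
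$$\#\{x\in\mathcal A:k\mid n(x)\}=\frac{\rho(k)}k\big(M+O(X^{1-\eta})\big), \tag{16}$$
for some $\eta=\eta(\varepsilon)>0$.

Put $w=\exp(\sqrt{\log X})$. Let $\mathcal B$ be the set of $x\in\mathcal A$ for which $n(x)$ has no prime factor in $\mathcal P$ below $w$, and let
$$M'=M\prod_{\ell\in\mathcal P,\ \ell<w}\Big(1-\frac{\rho(\ell)}\ell\Big)=X^{1-o(1)} .$$
Apply the fundamental lemma of the sieve [FI, Ch. 6] to (16), in dimension $2$ and with level $X^\varepsilon$. For squarefree $k\le zX^\varepsilon$ composed of primes of $\mathcal P$ that are at least $w$, it gives
$$\#\{x\in\mathcal B:k\mid n(x)\}=\frac{\rho(k)}kM'\Big(1+O\big(\exp(-\varepsilon\sqrt{\log X})\big)\Big). \tag{17}$$

For $\ell\nmid2D_1D_2$, the number of sifted classes is $\frac12(1-\chi_1(\ell))(1-\chi_2(\ell))$. The characters $\chi_1,\chi_2,\chi_1\chi_2$ are nonprincipal. For each of them, QRH and the explicit formula give
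$$\sum_{\ell\le y}\chi(\ell)\log\ell\ll y^\theta\log^2(Xy).$$
Hence, uniformly for $w\le y_1<y_2$,
$$\prod_{\ell\in\mathcal P,\ y_1\le\ell<y_2}\Big(1-\frac{\rho(\ell)}\ell\Big)^{-1}\le\Big(\frac{\log y_2}{\log y_1}\Big)^{1/2}\Big(1+O\Big(\frac1{\log y_1}\Big)\Big).$$

This is the hypothesis of Iwaniec's half-dimensional sieve ([Iw], [FI, Ch. 11]), whose sifting limit is $1$. With level $z^{1+\varepsilon}$, that sieve bounds the number of survivors below by a positive constant times
$$M'\prod_{\ell\in\mathcal P,\ w\le\ell<z}\Big(1-\frac{\rho(\ell)}\ell\Big),$$
minus the sum of the absolute remainders for $k\le z^{1+\varepsilon}$. By (17), the remainders are negligible.

So there are $X^{1-o(1)}$ values $x\in\mathcal A$ for which $n(x)$ has no prime factor in $\mathcal P$ below $z$. Discard the $O(X/z)$ values divisible by a prime $\ell\ge z$ that divides $D_1D_2$. The remaining values also satisfy $\gcd(n(x),D_1D_2)=1$.

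### Step 3: lifting

Take a remaining $x$. The algebra $B_x$ is definite, so it ramifies at an odd number of finite primes. These are the primes $\ell$ with $\chi_1(\ell)=-1$ and $v_\ell(n(x))$ odd. Such a prime is odd. It has $\chi_2(\ell)=-1$, because $D_1D_2\equiv x^2\pmod\ell$. It therefore lies in $\mathcal P$ and is at least $z$. Since $n(x)<X^2<z^3$, there is exactly one such prime $p$. This use of parity with the half-dimensional sieve goes back to Iwaniec.

Choose a maximal order $R\supset R_x$ and a supersingular curve $E_0$ with $\operatorname{End}E_0\cong R$. The order $R_x$ is already maximal at every prime dividing $D_1D_2$. So both embeddings $\mathbb Z[\phi_i]\subset R$ are optimal.

Choose the embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ so that $v(X-x)>0$. By (3), the elements $u_1,u_2$ act on the Lie algebra of $E_0$ as $\pm\sqrt{D_1},\pm\sqrt{D_2}$, with equal signs. Changing both signs if necessary, we may take the signs to be positive, and this does not change $x$.

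Deuring's lifting theorem ([GZ1, Prop. 2.7], [EOY, §3]) now lifts each $(E_0,u_i)$ to a CM curve of discriminant $D_i$. The two lifts have a matching at $p$ with invariant $x$. By Lemma 8, their $j$-invariants form a conjugate of $(j_1,j_2)$. Hence $p$ divides the norm of $j_1-j_2$.

A prime $p\ge z$ divides $n(x)$ for only $O(X/z)$ values $0<x<X$. Therefore
$$\omega(j_1-j_2)\ge zX^{-o(1)}\ge X^{1-4\varepsilon}G^{-1/4}$$
for large $X$. Since $G\le\gcd(D_1,D_2)$ and $\varepsilon$ was arbitrary, Theorem C follows. ∎
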